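\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{result}{Result}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Spectral Uniqueness of Bi-invariant Metrics]{Spectral Uniqueness of Bi-invariant Metrics on Simple Lie Groups of Large Rank}
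\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J53, 53C30, 22E46}
\keywords{Laplacian, isospectrality, Lie group, left-invariant metric, bi-invariant metric}

\begin{abstract}
Let $G$ be a compact connected simple Lie group of sufficiently large rank, not of the form $\SU(3n)/\Z_3$. We prove that no other left-invariant metric on $G$ has the Laplace spectrum of a given bi-invariant metric. This covers all but finitely many of the centerless groups and all but finitely many of the simply connected ones. Among metrics of no greater volume, it suffices to know the first $L$ distinct eigenvalues and their multiplicities, where $L$ does not depend on $G$.
\end{abstract}

\maketitle

\section{Introduction}

The {\bf spectrum} of a closed Riemannian manifold is the list of eigenvalues of its Laplacian on functions, each repeated according to its multiplicity. Manifolds with the same spectrum are called {\bf isospectral}. They need not be isometric, but one expects the most symmetric geometries to be recognizable from their spectra. Tanno confirmed this for round spheres of dimension at most six \cite{Ta}. For other symmetric spaces, most work restricts the competitors to homogeneous metrics; see \cite{BLP} for rank one and \cite{LR} for two families of higher rank.

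Among irreducible spaces, the hardest case of this restricted problem is a compact simple Lie group $G$ with a bi-invariant metric $g_0$. The left-invariant metrics depend on about $\frac12(\dim G)^2$ parameters, and there is no general formula even for their first eigenvalue. Moreover, on classical groups of large rank they include continuous isospectral families, some arbitrarily close to $g_0$ \cite{Sch,Pr}. Schueth proved that $g_0$ itself lies in no such family \cite{Sch}. Gordon, Schueth and Sutton then showed that it is spectrally isolated among left-invariant metrics, and they stated the conjecture that it is \emph{globally} determined by its spectrum in this class \cite{GSS}.

According to the account in \cite{LR}, the conjecture is known for $\SU(2)$ and $\SO(3)$ \cite{Ta,LSS} and, by a theorem of Lauret, for $\Sp(n)$ \cite{La}. Lauret shows that the multiplicity of the first eigenvalue of $\Sp(n)$ is, in essentially one way only, a sum of dimensions of irreducible representations. As he points out, this fails for the other simple groups. We prove the following.

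\begin{result}
Let $g_0$ be a bi-invariant metric on a compact connected simple Lie group $G$ of sufficiently large rank, and assume that $G$ is not of the form $\SU(3n)/\Z_3$.
\begin{enumerate}
\item A left-invariant metric isospectral to $g_0$ equals $g_0$. In particular, the conjecture holds for all but finitely many centerless groups and all but finitely many simply connected groups. (See Corollary~\ref{cor}.)
\item There is an absolute constant $L$ such that $g_0$ is the only left-invariant metric of volume at most $\vol(g_0)$ having the first $L$ distinct eigenvalues of $g_0$, with their multiplicities. (See Theorem~\ref{main}.)
\end{enumerate}
\end{result}

We do not settle the whole conjecture. The exceptional groups, finitely many classical groups and the family $\SU(3n)/\Z_3$ are not covered, and we give no explicit bound on the rank or on $L$.

As in \cite{La}, the starting point is the trace identity of \cite{GSS}. It forces a counterexample to have one of its lowest eigenvectors in a representation that is too large. We regard this eigenvector as a tensor and use the gaps in the spectrum to control its singular values. Products of the corresponding eigenfunctions then behave like products of Gaussian variables, and the spectrum of $g_0$ turns out to have no room for them. Several tools are adapted from elsewhere. Identities for integrals of four eigenfunctions are the basis of the spectral bootstrap \cite{BH}. Lemma~\ref{dirichlet} is a finite dimensional instance of the theory of noncommutative Dirichlet forms \cite{DL}. The use of small contractions to obtain Gaussian behavior goes back to \cite{NP}.

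Section~\ref{sec:main} states the main theorem and collects the tools. Section~\ref{sec:proj} proves it for the groups that do not act on the standard representation, and Section~\ref{sec:lin} for those that do.

\section{The main result and products of eigenfunctions}\label{sec:main}

\begin{dfn}
Two closed Riemannian manifolds are {\bf isospectral up to order $L$} if their first $L$ distinct eigenvalues agree and have the same multiplicities.
\end{dfn}

\begin{thm}\label{main}
There are integers $r_0$ and $L$ with the following property. Let $G$ be a compact connected simple Lie group of rank at least $r_0$, not isomorphic to any $\SU(3n)/\Z_3$, and let $g_0$ be a bi-invariant metric on $G$. If a left-invariant metric $g$ is isospectral to $g_0$ up to order $L$ and $\vol(g)\le\vol(g_0)$, then $g=g_0$.
\end{thm}

\begin{cor}\label{cor}
On such a group, every left-invariant metric isospectral to $g_0$ equals $g_0$.
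\end{cor}

The corollary holds because isospectral manifolds have equal volume.

We prove the theorem by contradiction. From now on we consider a sequence of counterexamples $(G,g)$ along which both the rank and $L$ tend to infinity, and we pass to subsequences freely. All asymptotic notation refers to this sequence, with the orders of tensors and the numbers of factors in products held fixed.

\subsection*{Degrees and levels}
The group $G$ is a quotient of $\widetilde G=\SU(N)$, $\Spin(N)$ or $\Sp(N/2)$, and $N\to\infty$. Let $V=\mathbb C^N$ be the standard representation of $\widetilde G$. Put $\VV=V\oplus\overline V$ and $\kappa=2$ in the unitary case, and $\VV=V$ and $\kappa=1$ otherwise. A tensor in $\VV^{\otimes k}$ is \emph{traceless} if it is annihilated by all invariant contractions of two factors.

The irreducible constituents of the traceless tensors of order $k$ are said to have {\bf degree} $k$. They are the $V_\alpha$, with $\alpha$ a partition of $k$, or in the unitary case the $V_{\alpha,\beta}$ with $|\alpha|+|\beta|=k$; see \cite{GW,Ko}. We abbreviate $V_{\alpha,\emptyset}$ to $V_\alpha$. Let $c(\alpha)$ be the sum of the contents of the boxes of $\alpha$, and $f_\alpha$ the number of standard tableaux. After rescaling both metrics, the Laplacian $\Delta_0$ of $g_0$ acts on these representations by
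\begin{equation}\label{casimir}
k(N\mp1)+2c(\alpha),\qquad\text{resp.}\qquad kN+2c(\alpha)+2c(\beta)-(|\alpha|-|\beta|)^2/N,
\end{equation}
with the upper sign in the orthogonal case. Their dimensions are asymptotic to $f_\alpha N^k/k!$, resp.\ $f_\alpha f_\beta N^k/(|\alpha|!\,|\beta|!)$.

An irreducible representation of dimension $O(N^k)$, or of eigenvalue at most $(k+\frac12)N$, has degree at most $k$. Indeed, both quantities increase when a dominant weight is added to the highest weight. So it suffices to check the fundamental representations and those of degree between $k+1$ and $2k$, where the claim is clear.

We call the set of eigenvalues of $(G,g_0)$ arising in degree $k$ the {\bf level} $k$. Its total multiplicity satisfies
\begin{equation}\label{mk}
m_k\le(1+o(1))(\kappa N^2)^k/k!,
\end{equation}
with asymptotic equality if all representations of degree $k$ descend to $G$. For each fixed $k$, the spectra of $g$ and $g_0$ eventually agree on $[0,kN]$. There are three types of groups to consider:
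\begin{enumerate}
\item[(I)] $\SU(N)$, $\SO(N)$, $\Spin(N)$ and $\Sp(N/2)$. All degrees descend.
\item[(II)] $\SU(N)/\Z_2$, $\SO(N)/\Z_2$, the half-spin groups and $\Sp(N/2)/\Z_2$. Exactly the even degrees descend.
\item[(III)] $\SU(N)/\Z_s$ with $s\ge4$. Here $V_{\alpha,\beta}$ descends when $s$ divides $|\alpha|-|\beta|$.
\end{enumerate}
The lowest non-zero level is $\ell=1$ in type (I) and $\ell=2$ in the other two types, where level $3$ is empty.

Let $(Y_i)$ be a $g$-orthonormal basis of the Lie algebra. On any unitary representation put $\Delta=-\sum Y_i^2$ and $\cE(v)=\ip{\Delta v}v$. By the Peter--Weyl theorem, the spectrum of $g$ consists of the eigenvalues of $\Delta$ on the irreducible representations $(R,\pi_R)$ of $G$, each counted $d_R=\dim R$ times. A vector in a representation of $G$ \emph{has level $k$} if it is a sum of eigenvectors whose eigenvalues lie in level $k$. If $P_R^{(k)}$ denotes the projection onto these vectors, then
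$$K^{(k)}(x)=\sum_Rd_R\Tr\bigl(P_R^{(k)}\pi_R(x)\bigr)$$
is real valued, and $K^{(k)}(e)=\|K^{(k)}\|^2=m_k$. Here and below, functions carry the $L^2$ norm of the Haar probability measure. We write $K=K^{(\ell)}$ and $m=m_\ell$.

\begin{dfn}
A {\bf stray vector} is a traceless tensor of order $2\ell$ that has level $\ell$.
\end{dfn}

\begin{lem}\label{stray}
The stray vectors form a non-zero space of bounded dimension. We have $K=K_\ell+K_{2\ell}$, where $K_k$ is real valued and of degree $k$, and $\theta=K_{2\ell}(e)/m$ is bounded away from zero.
\end{lem}

\begin{proof}
Since $m=O(N^{2\ell})$, vectors of level $\ell$ occur only in degrees $\ell$ and $2\ell$. Representations of degree $2\ell$ have dimension comparable to $m$. It remains to show that one of them does occur. If not, $\Delta_g$ and $\Delta_0$ have the same eigenvalues on the space of matrix coefficients of degree $\ell$. But by \cite[Proposition~3.1]{GSS}, the conditions $g\ne g_0$ and $\vol(g)\le\vol(g_0)$ imply that $\Delta_g$ has strictly larger trace than $\Delta_0$ on each finite dimensional right-invariant subspace of $L^2(G)$ on which $G$ acts nontrivially.
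\end{proof}

\subsection*{Positive functions}
Call a finite sum $\varphi=\sum_R\Tr(\Xi_R\pi_R)$ {\bf positive} if all $\Xi_R\ge0$. Products and complex conjugates of positive functions are positive. Let $\Pi_I$ be the spectral projection of $\Delta_g$ for a bounded set $I$, and $m(I)$ its rank. For positive $\varphi$, the formula $\nu_\varphi(I)=(\Pi_I\varphi)(e)$ defines a positive measure of mass $\varphi(e)$. Since $\|\varphi\|^2=\sum\Tr(\Xi_R^2)/d_R$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{count}
\nu_\varphi(I)^2\le m(I)\,\|\Pi_I\varphi\|^2 .
\end{equation}
The numbers $Y_i\varphi(e)$ are purely imaginary. Put $\gamma(\varphi)=\sum|Y_i\varphi(e)|^2$, which vanishes if $\varphi$ is real valued. When $\varphi(e)=1$, the product rule gives
\begin{equation}\label{mean}
\int\mu\,d\nu_{\varphi^j}(\mu)=j\,\Delta_g\varphi(e)+j(j-1)\gamma(\varphi).
\end{equation}

\subsection*{Three lemmas on tensors}
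Let $|T|$ denote the Hilbert norm of a tensor of order $k$. For $0<r<k$, a choice of $r$ factors turns $T$ into a linear map from (the duals of) these factors to the others. We call this map an \emph{$r$-flattening}, and write $\|T\|_{(r)}$ for the largest operator norm of an $r$-flattening. Note that $\|T\|_{(r)}=\|T\|_{(k-r)}$.

\begin{lem}\label{network}
The complete contraction of tensors $T_1,\dots,T_n$ along a graph without loops has modulus at most $\prod|T_i|$. If $T_1$ has order $k$ and is joined to $T_2$ by exactly $r$ edges, where $0<r<k$, then $|T_1|$ may be replaced by $\|T_1\|_{(r)}$.
\end{lem}

\begin{proof}
Order the vertices as $T_2,T_1,T_3,\dots,T_n$. Regard each as a map from its edges to earlier vertices to its edges to later ones. The contraction is the composition of these maps, tensored with identities.
\end{proof}

Let $\cM\subset L^2(\widetilde G)$ be the span of the matrix coefficients of $\VV$. We identify it isometrically with a subspace of $\End\VV=\VV\otimes\overline\VV$. If $f_1,\dots,f_n$ are functions of degrees $k_1,\dots,k_n$, let $\wick{f_1\cdots f_n}$ be the component of degree $\sum k_i$ of their product. We extend this notation multilinearly.

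\begin{lem}\label{wick}
\textup{(1)} There is a linear map assigning to each function $f$ of degree $k$ a \emph{symbol} $F\in S^k\cM$, such that $\|f\|^2=(1+o(1))\,k!\,|F|^2$. For traceless $\xi,\eta$, the symbol of $\ip{x\xi}\eta$ is $N^{-k/2}\Sym(\xi\otimes\bar\eta)$. Real functions have real symbols.

\textup{(2)} Let $f_i$ have symbol $F_i$, and let $F=F_1\otimes\dots\otimes F_n$ have order $k$. Then
$$\|\wick{f_1\cdots f_n}\|^2\le(1+o(1))\sum_{\sigma\in S_k}\ip{\sigma F}F .$$

\textup{(3)} Let $f_i=\ip{x\xi_i}{\xi_i}$ with $\xi_i$ traceless unit tensors. Then $\wick{f_1\cdots f_n}$ and $f_1\cdots f_n-\wick{f_1\cdots f_n}$ are positive. The value of the latter at $e$ is $O(\delta^2/N)$, where $\delta=O(1)$ is the largest norm of a contraction of two factors of $\xi_1\otimes\dots\otimes\xi_n$.
\end{lem}

\begin{proof}
Multiplication $S^k\cM\to L^2(\widetilde G)$ is $\widetilde G\times\widetilde G$-equivariant. By Cauchy's formula, $S^k\cM$ contains $R\otimes\overline R$ exactly once for each $R$ of degree $k$, and the orthogonal complement of these summands is mapped into lower degrees. Define the symbol of $f$ to be its preimage in the sum of these summands. It is given by the stated formula.

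Let $\xi,\eta$ be unit vectors in one copy of $R$. By Schur orthogonality for the symmetric group, $|\Sym(\xi\otimes\bar\eta)|^2$ equals $1/f_\alpha$, resp.\ $|\alpha|!\,|\beta|!/(k!f_\alpha f_\beta)$. Since $\|\ip{x\xi}\eta\|^2=1/d_R$, we obtain (1). The symbol of $\wick{f_1\cdots f_n}$ is an orthogonal projection of $\Sym F$, which gives (2).

In (3), write $\bigotimes\xi_i=\xi'+\xi''$ with $\xi'$ traceless and $\xi''$ orthogonal to all traceless tensors. The two functions are $\ip{x\xi'}{\xi'}$ and $\ip{x\xi''}{\xi''}$. On a product of $k$ factors $V$ or $\overline V$, the Casimir operator equals $kN-2\sum C^*C$ up to a bounded operator, where $C$ runs over the contractions. As $\xi''$ involves only degrees at most $k-2$, it follows that $\sum|C\xi''|^2\ge(N-O(1))|\xi''|^2$.
\end{proof}

\begin{lem}\label{dirichlet}
Let $T$ be a linear map between finite dimensional unitary representations of $\widetilde G$.
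\begin{enumerate}
\item Let $h$ be an odd function with Lipschitz constant $A$, and let $h(T)$ be obtained by applying $h$ to the singular values of $T$. Then $\cE(h(T))\le A^2\cE(T)$.
\item If $\Delta T=\mu T$, then $\cE(TT^*)+\cE(T^*T)\le\frac83\mu\Tr\bigl((T^*T)^2\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ have eigenvalues $t_a$. In an orthonormal eigenbasis,
$$\ip{\Delta h_1(D)}{h_2(D)}=\sum_{i,a,b}|(Y_i)_{ab}|^2\,(h_1(t_a)-h_1(t_b))\,(h_2(t_a)-h_2(t_b))$$
for real functions $h_1,h_2$. This gives (1). Since $(s^2-t^2)^2\le\frac43(s-t)(s^3-t^3)$, it also gives $\cE(D^2)\le\frac43\ip{\Delta D}{D^3}=\frac43\mu\Tr D^4$, which is (2).
\end{proof}

\section{Proof of the main result for types (II) and (III)}\label{sec:proj}

In this section $\ell=2$. Every non-zero eigenvalue is at least $2N-O(1)$, and every eigenvalue above level $2$ is at least $4N-O(1)$.

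\begin{lem}\label{spread}
Every unit stray vector $T$ satisfies $\|T\|_{(1)}=o(1)$.
\end{lem}

\begin{proof}
We may assume that $T$ is an eigenvector lying in a product of four factors $V$ or $\overline V$. Consider a $1$-flattening and put $\tau=\Tr((T^*T)^2)$. The scalar part of $T^*T$ has squared norm $1/N$, so $\cE(T^*T)\ge2N\tau-O(1)$.

The operator $TT^*$ is a tensor of order $6$. Each of its contractions is either zero or a partial trace of an operator of trace norm one. By the proof of Lemma~\ref{wick}(3), its traceless part has squared norm $\tau-O(1/N)$. There are no vectors of level $2$ in degree $6$, so $\cE(TT^*)\ge4N\tau-O(1)$. Lemma~\ref{dirichlet}(2) now gives $6N\tau\le\frac{16}3N\tau+O(1)$. Hence $\tau=O(1/N)$.
\end{proof}

\begin{lem}\label{growth}
There is no sequence of unit stray vectors with $\|T\|_{(2)}=o(1)$.
\end{lem}

\begin{proof}
Suppose there is, and let $\varphi=\operatorname{Re}\ip{xT}T$. Its symbol satisfies $|F|\le N^{-2}$ and $\|F\|_{(r)}=o(N^{-2})$ for $r=1,2,3$. Fix $j$ and put $\psi=\wick{\varphi^j}$. By Lemma~\ref{network}, the only permutations that contribute more than $o(N^{-4j})$ in Lemma~\ref{wick}(2) are those mapping each block of four indices onto a block. Therefore
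$$\|\psi\|^2\le(24^jj!+o(1))N^{-4j}.$$
By Lemma~\ref{wick}(3) and \eqref{mean}, the measure $\nu_\psi$ has mass $1-o(1)$ and first moment at most $2jN+O(1)$. So it gives mass at least $1/(2j+1)-o(1)$ to the levels up to $2j$. Now \eqref{mk} and \eqref{count} yield
$$(2j)!\le(2j+1)^2\,96^j\,j!.$$
Since $(2j)!/j!\ge j^j$, this is false for $j=200$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for type \textup{(III)}]
The only representation of degree $2$ is the adjoint representation, so $m=(N^2-1)^2$. In degree $4$ there are $R_+=V_{(2),(2)}$ and $R_-=V_{(1,1),(1,1)}$, with
$$\dim R_\pm=\tfrac14N^2(N\mp1)(N\pm3),$$
and two representations of dimension $\frac14(N^2-1)(N^2-4)$. If $s=4$, there are also the $V_\alpha$ with $|\alpha|=4$ and their duals.

Let $n(R)$ be the dimension of the level $2$ subspace of $R$. Dual representations have the same $n(R)$. The sum $\sum n(R)d_R$ over degree $4$ is divisible by $N^2-1$. It is the value at $N$ of a polynomial with bounded coefficients in $\frac1{24}\Z$, so for large $N$ this polynomial vanishes at $\pm1$. By the hook content formula, the only $V_\alpha$ whose dimension polynomials do not vanish at both points are $\Lambda^4V$ and $S^4V$. We obtain
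$$n(R_+)=2n(\Lambda^4V),\qquad n(R_-)=2n(S^4V),$$
where the right sides are zero if $s>4$. These numbers cannot both be positive, since that would give $m\ge(\frac76-o(1))N^4$. Choose a unit stray eigenvector $T$ in an irreducible representation. Take it in $\Lambda^4V$ if $n(R_+)>0$, and in $S^4V$ if $n(R_-)>0$.

Consider any $2$-flattening of $T$. Let $\rho$ be $TT^*$ or $T^*T$, and put $\tau=|\rho|^2$. The tensor $\rho$ has two factors $V$ and two factors $\overline V$. Let $\iota$ exchange the former and, at the same time, the latter. It maps positive operators to positive operators, both on $V\otimes V$ and on $V\otimes\overline V$. So $\ip{\iota\rho}\rho\ge0$, and the $\iota$-invariant part of $\rho$ has squared norm at least $\tau/2$. As in Lemma~\ref{spread}, passing to the traceless part costs only $O(1/N)$. Hence the component of $\rho$ in $R_+\oplus R_-$ has squared norm at least $\tau/2-O(1/N)$.

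This component has no part of level $2$. That is clear if $n(R_\pm)=0$. If $T\in\Lambda^4V$ was chosen because $n(R_+)>0$, the component lies in $R_-$, and $n(R_-)=0$. The remaining case is symmetric. It follows that $\cE(\rho)\ge3N\tau-O(1)$, and Lemma~\ref{dirichlet}(2) again gives $\tau=O(1/N)$. Thus $\|T\|_{(2)}=o(1)$, contrary to Lemma~\ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for type \textup{(II)}]
We will show that some stray vector is close to a tensor square. Its square root will have too little energy.

Let $\psi=\wick{K^2}/m^2$. The measure $\nu_\psi$ has mass $1-o(1)$ and first moment at most $4N+O(1)$. Lemma~\ref{wick} gives $\|\psi\|=O(1/m)$, so by \eqref{count} the mass below level $4$ is $o(1)$. Hence the mass of level $4$ is $1-o(1)$. Since $m_4\sim m^2/6$, another application of \eqref{count} gives
\begin{equation}\label{six}
\|\wick{K_2^2}\|^2+4\|\wick{K_2K_4}\|^2+\|\wick{K_4^2}\|^2\ge(6-o(1))m^2 .
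\end{equation}

Let $F_2$ and $F_4$ be the symbols of $K_2$ and $K_4$, and put $F=F_4/|F_4|$. Then
\begin{equation}\label{finite}
F=\sum c_a\,T_a\otimes\overline{T_a},
\end{equation}
with boundedly many unit stray vectors $T_a$ and bounded coefficients $c_a$. In particular $\|F\|_{(1)}=o(1)$, where $F$ is viewed as a tensor of order $4$ over $\cM$. Let $M$ be its $2$-flattening, which is a real symmetric operator on $\cM\otimes\cM$, and put $t=\Tr M^4$.

We bound the terms of \eqref{six} by Lemmas~\ref{network} and~\ref{wick}. The first is at most $(6(1-\theta)^2+o(1))m^2$. In the last, $\binom4r^2(4!)^2$ permutations move $r$ indices from one block to the other, so it is at most $(2+36t+o(1))\theta^2m^2$. In $\|\wick{K_2K_4}\|^2$, the permutations preserving the blocks contribute $(\theta(1-\theta)+o(1))m^2$, and those moving one index contribute $o(m^2)$. Those moving two give the squared norm of the contraction of $F_4$ with both indices of $F_2$. As an operator on $\VV^{\otimes2}$, $F_2$ has norm $O(N)$. So by \eqref{finite} this contraction has norm $O(N|F_4|)=O(N^3)=o(m)$. Altogether, \eqref{six} implies
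\begin{equation}\label{tlow}
8\theta(1-\theta)+(4-36t)\theta^2\le o(1).
\end{equation}

As a tensor of order $4$, $M^3$ is fixed by the eight permutations that preserve the splitting of its indices into two pairs. For every other $\sigma$, Lemma~\ref{network} gives $|\ip{\sigma M^3}{M^3}|\le\|F\|_{(1)}$. Therefore
$$t^2=\ip F{\Sym M^3}^2\le\tfrac13\Tr M^6+o(1)\le\tfrac13\|M\|_\op^2\,t+o(1).$$
Since $\|M\|_\op^2\le\sqrt t$, we get $t\le\frac19+o(1)$. By \eqref{tlow} and Lemma~\ref{stray}, $t\to\frac19$, and hence $\|M\|_\op^2\to\frac13$.

Let $q$ be a real unit eigenvector of $M$ with eigenvalue $\pm3^{-1/2}+o(1)$. Being a bounded multiple of $Mq$, it is symmetric and $\|q\|_{(1)}=o(1)$. Thus $|\Sym(q\otimes q)|^2\to\frac13$, and
\begin{equation}\label{square}
F=\pm\sqrt3\,\Sym(q\otimes q)+o(1).
\end{equation}

Now regard $F$ and $q$ as operators on $\VV^{\otimes4}$ and $\VV^{\otimes2}$. Then $\Sym(q\otimes q)=\frac13(q_{12}q_{34}+q_{13}q_{24}+q_{14}q_{23})$. Pairing \eqref{square} with \eqref{finite} shows that $\|q\|_\op$ is bounded away from zero. Choose unit vectors $\eta,\zeta\in\VV^{\otimes2}$ with $q\eta=\|q\|_\op\zeta$.

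The vector $\eta$ is a bounded multiple of $(Mq)^*\zeta$. By \eqref{finite}, it is therefore a sum of contractions of the $T_a$ with bounded tensors of order two, and so $\|\eta\|_{(1)}=o(1)$. The vectors $q_{13}q_{24}(\eta\otimes\eta)$ and $q_{14}q_{23}(\eta\otimes\eta)$ have flattenings of the form $q\Theta q^{\mathsf T}$ with $\|\Theta\|_\op=\|\eta\|_{(1)}^2$. Their norms thus tend to zero, and
$$F(\eta\otimes\eta)=\pm3^{-1/2}\|q\|_\op^2\,\zeta\otimes\zeta+o(1).$$
The left side is a stray vector. After symmetrizing and normalizing, we obtain a unit stray vector $T=\zeta\otimes\zeta+o(1)$ in $S^2(\VV^{\otimes2})$.

Write $T=\sum s_iz_i\otimes z_i$ with $z_i$ orthonormal and $s_1\ge s_2\ge\dots\ge0$. Then $s_1\to1$ and $s_2\to0$. By Lemma~\ref{dirichlet}(1),
$$2\cE(z_1)\le\cE(z_1\otimes z_1)\le(1+o(1))\,\cE(T)=(2+o(1))N.$$
But $z_1$ is traceless because $T$ is, and $\VV^{\otimes2}$ is a representation of $G$. Hence $\cE(z_1)\ge2N-O(1)$, a contradiction.
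\end{proof}

\begin{rem}
On $\SU(3n)/\Z_3$, representations of degree $3$ descend and could carry on the order of $N$ vectors of level $2$. The divisibility argument used for type (III) then fails. This is why the family is excluded.
\end{rem}

\section{Proof of the main result for type (I)}\label{sec:lin}

Here level $1$ is a single eigenvalue $\lambda=N+O(1)$ of multiplicity $m=\kappa N^2$, and $m_j\sim m^j/j!$. So the levels have just enough room for all products of first eigenfunctions, and we must use the positions of the eigenvalues within a level. The {\bf shift} of an eigenvalue $\mu$ of level $j$ is the integer nearest to $\mu-j\lambda$. By \eqref{casimir}, it equals $2c(\alpha)$, resp.\ $2c(\alpha)+2c(\beta)$, and differs from $\mu-j\lambda$ by $o(1)$. In level $2$ the shifts are $\pm2$, and in the unitary case also $0$. The eigenvalue of shift $0$ is $2N$, with multiplicity $(N^2-1)^2$.

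We begin with the arithmetic argument of \cite{La}. The representations of degree $2$ have dimensions of the form $N(N\pm1)/2$, with one exception. The exception is the traceless part of $S^2V$, of $\Lambda^2V$ or of $\End V$ in the orthogonal, symplectic or unitary case, respectively. Reducing $2m$ modulo $N$ shows that it carries no stray vector. In the symplectic case there is then no stray vector at all, because $N$ is even. This contradicts Lemma~\ref{stray}.

In the other two cases, let $U\subset V$ and $U_W\subset W$ be the level $1$ subspaces, where $W$ is $\Lambda^2V$ or $S^2V$. Denote their dimensions by $a$, $b$ and $c$, in this order. In the orthogonal case $c=0$ and $b\in\{1,2\}$. In the unitary case $2a+(N-1)b+(N+1)c=2N$, so
\begin{equation}\label{patterns}
(b,c)\in\{(1,0),\ (0,1),\ (2,0),\ (1,1)\}.
\end{equation}

Let $T\in U_W$ be a unit vector, real in the orthogonal case, and put $\tau=\Tr((T^*T)^2)$. The traceless parts of $TT^*$ and $T^*T$ lie in the exceptional representation above. So Lemma~\ref{dirichlet}(2) gives $4N\tau\le\frac83N\tau+O(1)$, that is, $\tau=O(1/N)$. Consequently
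\begin{equation}\label{flat}
\|T\|_{(1)}=o(1)\quad\text{for every unit stray vector }T.
\end{equation}

\begin{lem}\label{tight}
Put $\varphi=K/m$. For each fixed $j$,
$$\bigl\|\wick{\varphi^j}-K^{(j)}/m_j\bigr\|^2=o(1/m_j)\qquad\text{and}\qquad\int_{\mu\notin\text{\rm level }j}|\mu-j\lambda|\,d\nu_{\varphi^j}=o(1).$$
Moreover, $\nu_{\varphi^j}(\mu)=m(\mu)/m_j+o(1)$ for each $\mu$ in level $j$.
\end{lem}

\begin{proof}
Let $\psi=\wick{\varphi^j}$. By \eqref{flat} and Lemmas~\ref{network} and~\ref{wick},
$$\|\wick{K_1^iK_2^{j-i}}\|^2\le\bigl(i!\,(j-i)!\,(1-\theta)^i\theta^{j-i}+o(1)\bigr)m^j .$$
These functions have distinct degrees, so $\|\psi\|^2\le(j!+o(1))/m^j=(1+o(1))/m_j$.

The function $\varphi$ is the average of $\ip{x\xi}\xi$ over orthonormal bases of the level $1$ subspaces, a vector in $R$ having weight $d_R/m$. A contraction involving a stray vector is $o(1)$ by \eqref{flat}. The contraction of two independently chosen vectors of degree one has mean square $O(1/N)$ by Bessel's inequality. So Lemma~\ref{wick}(3) gives $\psi(e)=1-o(1/N)$.

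By \eqref{count}, $\nu_\psi$ has mass $O(1/N)$ below level $j$. By \eqref{mean}, its first moment is at most $j\lambda$. So the mass of level $j$, which equals $\ip\psi{K^{(j)}}$, tends to $1$. Expanding the square proves the first assertion.

The Cauchy--Schwarz inequality now gives the last assertion. It also shows that $\nu_\psi$, and hence $\nu_{\varphi^j}$, has mass $o(1/N)$ below level $j$. Transposing partitions reverses the shift and asymptotically preserves dimensions. Therefore the integral of $\mu-j\lambda$ against $\nu_{\varphi^j}$ is $o(1)$ on level $j$, as it is below level $j$. The total integral is zero by \eqref{mean}, so the part above level $j$ is $o(1)$ as well.
\end{proof}

Call a positive function $\chi$ with $\chi(e)=1$ {\bf dominated} if $C\varphi-\chi$ is positive for some constant $C$ independent of $N$. Examples are $\ip{xT}T$ for a unit vector $T\in U_W$, the average of $\ip{xu}u$ over an orthonormal basis of a subspace of $U$ of dimension comparable to $N$, and the conjugates of these. The measure of a product of $j$ dominated functions is at most $C^j\nu_{\varphi^j}$.

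\begin{lem}\label{gradient}
If $\chi$ is dominated, then $\gamma(\chi)=o(1)$.
\end{lem}

\begin{proof}
Fix $l\le j$, and give each representation $R$ of degree $j$ the weight $d_R^2/m_j$. In the limit, each partition labeling $R$ has the Plancherel distribution, given its size. By Schensted's theorem \cite{Sc}, its first row is distributed as the length of the longest increasing subsequence of a random permutation. That length is at least $l$ with probability at most $\binom jl/l!\le2^j/l!$. The shift is always at most $j^2$, and it is at most $jl$ if all rows are shorter than $l$. So \eqref{mean} and Lemma~\ref{tight} give
$$j(j-1)\gamma(\chi)\le jl+2j^2(2C)^j/l!+o(1).$$
Take $l=\lceil\epsilon j\rceil$, and let first $N$ and then $j$ tend to infinity. We get $\limsup\gamma(\chi)\le\epsilon$ for every $\epsilon\in(0,1)$.
\end{proof}

For dominated $\chi_1,\chi_2$, the product rule and the last two lemmas give
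\begin{equation}\label{balance}
\int_{\text{level }2}(\mu-2\lambda)\,d\nu_{\chi_1\chi_2}=o(1),\qquad\int_{\mu\notin\text{level }2}|\mu-2\lambda|\,d\nu_{\chi_1\chi_2}=o(1).
\end{equation}
The same two estimates hold for the spectral measure of any unit vector in $U_W\otimes U_{W'}$ or $U_W\otimes\overline{U_{W'}}$. Indeed, the compression of $\Delta-2\lambda$ to such a space is that of $-2\sum Y_i\otimes Y_i$, which is $o(1)$ by Lemma~\ref{gradient} and polarization. The second integral is a positive quadratic form on a space of bounded dimension, and it is $o(1)$ on a basis of product vectors.

\begin{lem}\label{zero}
Consider the following pairs $(\cS,R)$, the last three in the unitary case only:
\begin{enumerate}
\item $\cS=S^2U_W$ and $R=V_{(2,2)}$, if $bc=0$ and $U_W\ne0$;
\item $\cS=U_W\otimes\overline{U_{W'}}\ne0$, with $R$ the traceless part of $W\otimes\overline{W'}$;
\item $\cS=U\otimes U_W$ and $R=V_{(2,1)}$, if $b+c=\dim U_W=1$;
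\item $\cS=\overline U\otimes U_W$, with $R$ the traceless part of $\overline V\otimes W$, if $b+c=\dim U_W=1$.
\end{enumerate}
In each case, the vectors of level $2$ and shift $0$ in $R$ form a space of dimension $(1+o(1))\dim\cS$.
\end{lem}

\begin{proof}
Let $p\colon\cS\to R$ be the orthogonal projection. By \eqref{flat}, contractions and permutations that mix the two factors are negligible. Hence $|p\xi|^2=(w+o(1))|\xi|^2$ uniformly on $\cS$. Here $w=1$ in cases (2) and (4). In cases (1) and (3) we have $w=\frac23$, since the totally skew or totally symmetric component takes one third. In every case $d_R\dim\cS$ is comparable to $N^4$.

The coefficient $\Xi_R$ of $\wick{\varphi^2}$ has range in $p\cS$. If $Q$ is the projection onto $(p\cS)^\perp$, the first assertion of Lemma~\ref{tight} therefore gives
\begin{equation}\label{inside}
|QP_R^{(2)}|^2=o(N^4/d_R)=o(\dim\cS).
\end{equation}
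Conversely, by \eqref{balance} the vectors of an orthonormal basis of $\cS$ are, in mean square, within $o(1)$ of level $2$. So $P_R^{(2)}$ has rank $(1+o(1))\dim\cS$.

Suppose that the eigenspace of shift $2$ in $R$ has dimension comparable to $\dim\cS$. By \eqref{inside}, there is a subspace $\cS'\subset\cS$ of comparable dimension such that $p\xi$ is within $o(1)$ of that eigenspace for every unit $\xi\in\cS'$. Since all shifts in level $2$ are at least $-2$, the first integral in \eqref{balance}, taken for the spectral measure of such a $\xi$, is at least
$$2w-2(1-w)-o(1)\ge\tfrac23-o(1).$$
This contradicts \eqref{balance} directly in cases (1) and (2), and after averaging over an orthonormal basis of $\cS'$ in cases (3) and (4). The shift $-2$ is excluded in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for type \textup{(I)}]
In the orthogonal case level $2$ has no eigenvalue of shift $0$, so case (1) of Lemma~\ref{zero} is already a contradiction. In the unitary case we go through \eqref{patterns}, recalling that the eigenvalue $2N$ has multiplicity less than $N^4$.

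If $(b,c)=(2,0)$, case (2) of the lemma contributes $(1+o(1))N^4$ to this multiplicity. Case (1) and its dual contribute a further $(\frac12+o(1))N^4$, which is too much.

If $b+c=1$, then $a\sim N/2$. Cases (2), (3) and (4), together with the duals of the last two, contribute $(\frac14+\frac13+\frac12+o(1))N^4$. This is again too much.

It remains to treat $(b,c)=(1,1)$. Let $J\in\Lambda^2V$ and $S\in S^2V$ be unit stray vectors. We first locate all of level $2$. By case (2) of the lemma, the eigenvalue $2N$ occurs once in each of the four $V_{\alpha,\beta}$ with $|\alpha|=|\beta|=2$. These account for all but $2N^2-1$ of its multiplicity. The rest must come from degrees at most $2$. Reducing modulo $N$, we see that the adjoint representation occurs exactly once. Let $X$ be a traceless Hermitian matrix spanning its $2N$-eigenspace.

The products $J\otimes J$, $S\otimes S$ and $J\otimes S$ have six irreducible components, of types
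$$\Lambda^4V,\ V_{(2,2)};\qquad S^4V,\ V_{(2,2)};\qquad V_{(3,1)},\ V_{(2,1,1)}.$$
By \eqref{flat}, their norms are bounded below, and the two vectors in $V_{(2,2)}$ are asymptotically orthogonal. By \eqref{balance}, all six are within $o(1)$ of level $2$. So these representations occur in level $2$ with at least the multiplicities listed, necessarily with shifts $\pm2$. Together with their duals they have dimension $2\dim S^2(V\otimes V)=N^2(N^2+1)$. This is exactly the total multiplicity of the shifts $\pm2$. Hence nothing else occurs there. In particular, a representation on which the center acts trivially has no eigenvalue in $(0,2N)$.

Now let
$$\chi=\frac{N-1}{2N}\ip{xJ}J+\frac{N+1}{2N}\ip{xS}S .$$
The probability measure $\nu_{\chi\bar\chi}$ has mass $\|\chi\|^2=N^{-2}$ at $0$ and no mass in $(0,2N)$. Its mean is $2\lambda-2\gamma(\chi)\le2N(1-N^{-2})$. It is therefore supported on $\{0,2N\}$. Contracting $J\otimes\bar J$, $S\otimes\bar S$ and $J\otimes\bar S$, we conclude that
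\begin{equation}\label{span}
JJ^*,\ SS^*,\ JS^*\in\operatorname{span}\{1,X\}.
\end{equation}

Next we compute $\tau_T=\Tr((TT^*)^2)$ for $T=J$ and $T=S$. On a product of four representations, the operator $\Delta_{12}+\Delta_{13}+\Delta_{14}-\sum_i\Delta_i$ is annihilated by every invariant linear form; the subscripts indicate the factors on which $\Delta$ acts. Apply this to the form $\Tr(AB^*CD^*)$ at $A=B=C=D=T$. With $\xi=T\otimes T$, and $\sigma$ a transposition of one index from each factor, we get
$$2\cE(TT^*)+\ip{\Delta\xi}{\sigma\xi}=4\lambda\tau_T .$$
Here $\ip\xi{\sigma\xi}=\tau_T$, and $\cE(TT^*)=2N(\tau_T-1/N)$ by \eqref{span}. Thus
$$\ip{(\Delta-2\lambda)\xi}{\sigma\xi}=4-2N\tau_T+o(1).$$
The component of $\xi$ in $\Lambda^4V$, resp.\ $S^4V$, is $\xi'=\frac13(\xi\mp\sigma\xi\mp\sigma'\xi)$, where $\sigma'$ is another such transposition. Its squared norm tends to $\frac13$, and the level $2$ subspace of that representation is a line of shift $\pm2$. By \eqref{balance}, the number $\ip{(\Delta-2\lambda)\xi}{\xi'}=\ip{(\Delta-2\lambda)\xi'}{\xi'}$ has modulus $\frac23+o(1)$, while $\ip{(\Delta-2\lambda)\xi}\xi=o(1)$. So $|4-2N\tau_T|\to1$. Along a subsequence,
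\begin{equation}\label{taus}
\text{each of }\frac1{N\tau_J}\text{ and }\frac1{N\tau_S}\text{ tends to }\frac23\text{ or to }\frac25 .
\end{equation}

In particular, $JJ^*$ and $SS^*$ are not scalar, so by \eqref{span} $X$ is a real affine function of each. The antilinear maps $v\mapsto J\bar v$ and $v\mapsto S\bar v$ have squares $-JJ^*$ and $SS^*$, and therefore commute with $X$. In an orthonormal eigenbasis of $X$, the matrices $J$ and $S$ are thus block diagonal. On each block, $JS^*$ is scalar by \eqref{span}. It is also the product of a skew and a symmetric matrix, so it has trace zero. Hence $JS^*=0$.

It follows that on each eigenspace of $X$ one of the scalars $JJ^*$, $SS^*$ vanishes. Each of them vanishes on at most one eigenspace. So there are exactly two eigenspaces, and $JJ^*$ and $SS^*$ are multiples of complementary projections. This means $1/\tau_J+1/\tau_S=N$, which contradicts \eqref{taus} and completes the proof.
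\end{proof}

\begin{thebibliography}{GSS}

\bibitem[BLP]{BLP} R. G. Bettiol, E. A. Lauret and P. Piccione, \emph{The first eigenvalue of a homogeneous CROSS}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[BH]{BH} J. Bonifacio and K. Hinterbichler, \emph{Bootstrap bounds on closed Einstein manifolds}, arXiv:2007.10337.

\bibitem[DL]{DL} E. B. Davies and J. M. Lindsay, \emph{Non-commutative symmetric Markov semigroups}, Math. Z. \textbf{210} (1992), 379--411.

\bibitem[GW]{GW} R. Goodman and N. R. Wallach, \emph{Symmetry, Representations, and Invariants}, Grad. Texts in Math. 255, Springer, 2009.

\bibitem[GSS]{GSS} C. S. Gordon, D. Schueth and C. J. Sutton, \emph{Spectral isolation of bi-invariant metrics on compact Lie groups}, Ann. Inst. Fourier \textbf{60} (2010), 1617--1628.

\bibitem[Ko]{Ko} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. \textbf{74} (1989), 57--86.

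\bibitem[La]{La} E. A. Lauret, \emph{Spectral uniqueness of bi-invariant metrics on symplectic groups}, Transform. Groups \textbf{24} (2019); arXiv:1706.09012.

\bibitem[LR]{LR} E. A. Lauret and J. S. Rodr\'iguez, \emph{Spectrally distinguishing symmetric spaces I}, arXiv:2311.09719.

\bibitem[LSS]{LSS} S. Lin, B. Schmidt and C. J. Sutton, \emph{Geometric structures and the Laplace spectrum, part II}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[NP]{NP} D. Nualart and G. Peccati, \emph{Central limit theorems for sequences of multiple stochastic integrals}, Ann. Probab. \textbf{33} (2005), 177--193.

\bibitem[Pr]{Pr} E. Proctor, \emph{Isospectral metrics and potentials on classical compact simple Lie groups}, Michigan Math. J. \textbf{53} (2005), 305--318.

\bibitem[Sc]{Sc} C. Schensted, \emph{Longest increasing and decreasing subsequences}, Canad. J. Math. \textbf{13} (1961), 179--191.

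\bibitem[Sch]{Sch} D. Schueth, \emph{Isospectral manifolds with different local geometries}, J. Reine Angew. Math. \textbf{534} (2001), 41--94.

\bibitem[Ta]{Ta} S. Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. \textbf{25} (1973), 391--403.

\end{thebibliography}

\end{document}
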